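\documentclass[oneside]{amsart}
\usepackage[a4paper]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Hn}{\mathcal{H}^n}
\newcommand{\one}{\mathbf{1}}
\newcommand{\med}{\operatorname{med}}

\begin{document}

\title[The David--Semmes problem with a missing component]{Median method and the David--Semmes problem with a missing component}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how many components of the codimension one Riesz transform are needed to detect rectifiability. In $\R^{n+1}$, any $n$ components control the whole transform on $L_2(\mu)$, for every measure $\mu$ with bounded upper density. Two components cannot be omitted.

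This decides the David--Semmes problem for the classical layer potentials. An Ahlfors regular domain has uniformly rectifiable boundary if and only if the tangential gradient of its single layer potential is bounded on $L_2$. The same statement for the double layer potential is true in the plane and false in every higher dimension.

The proof rests on a Jensen inequality for Riesz transforms, with two auxiliary steps that resemble the complex median method of Wei and Zhang. It has three features: $(a)$ it uses no curvature formula and works in all dimensions; $(b)$ the omitted direction may vary measurably from point to point; $(c)$ the estimate is linear and needs no lower bound on the measure.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The link between singular integrals and rectifiability began with the Cauchy integral. Calder\'on \cite{Cal} proved its boundedness on Lipschitz graphs of small slope, and Coifman, McIntosh and Meyer \cite{CMM} removed the smallness condition. David \cite{Da} then identified the curves on which it is bounded. In higher dimensions, David and Semmes \cite{DS1,DS2} showed that an Ahlfors regular set is uniformly rectifiable exactly when all smooth odd Calder\'on--Zygmund kernels give bounded operators on it. They asked whether the Riesz kernel alone is enough.

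Mattila, Melnikov and Verdera \cite{MMV} answered this for one-dimensional sets, and Nazarov, Tolsa and Volberg \cite{NToV1,NToV2} in codimension one. D\k{a}browski and Tolsa \cite{DT} later described all measures with bounded codimension one Riesz transform. The remaining codimensions are treated in the recent preprint \cite{OA}.

These theorems assume that the whole vector of Riesz transforms is bounded. The boundary operators of potential theory contain only a part of that vector. The adjoint double layer potential is its normal component, and the tangential gradient of the single layer potential consists of the other components. Both are bounded on uniformly rectifiable domains \cite{HMT}, whereas characterizations of such domains, as in \cite{MiMV}, use the full vector. We ask which parts of the Riesz transform force rectifiability.

We fix the setting. Let $n\ge1$, $d=n+1$ and $k(z)=z/|z|^{d}$ on $\R^d\setminus\{0\}$. For a positive Radon measure $\mu$ on $\R^d$, put
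\[
R_\varepsilon f(x)=\int_{|x-y|>\varepsilon}k(x-y)f(y)\,d\mu(y),
\]
\[
\|R\|_\mu=\sup_{\varepsilon>0}\|R_\varepsilon\|_{L_2(\mu)\to L_2(\mu;\R^d)},\qquad
[\mu]=\sup_{x\in\R^d,\ r>0}\frac{\mu(B(x,r))}{r^n}.
\]
Balls are open. We call $\mu$ Ahlfors regular if $\mu(B(x,r))$ is comparable to $r^n$ for $x\in\operatorname{supp}\mu$ and $0<r<\operatorname{diam}(\operatorname{supp}\mu)$. It is uniformly rectifiable if, in addition, a fixed proportion of the mass of each such ball lies on the image of an $n$-dimensional ball of radius $r$ under a map with uniformly bounded Lipschitz constant.

The first assertion below is from \cite{DS1,MMV,NToV1}, and the second from \cite{Le,NToV2}.

\begin{thm}\label{known1}
An Ahlfors regular measure $\mu$ on $\R^{n+1}$ is uniformly rectifiable if and only if $\|R\|_\mu<\infty$. If $E$ is a Borel set with $\Hn(E)<\infty$ and $\|R\|_{\Hn|_E}<\infty$, then $E$ is $n$-rectifiable.
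\end{thm}

In the plane one fixed coordinate suffices. This is a special case of a theorem of Chousionis, Mateu, Prat and Tolsa \cite{CMPT}. The corresponding result for capacities is due to Mateu, Prat and Verdera \cite{MPV}.

\begin{thm}\label{known2}
For $n=1$, Theorem \ref{known1} remains true with $z_1/|z|^2$ in place of $k(z)$.
\end{thm}

Theorem \ref{known2} rests on the symmetrization of Melnikov and Verdera \cite{MV}, whose positivity is lost for $n\ge2$ by a result of Farag \cite{Fa}. We know of no earlier analogue of Theorem \ref{known2} for $n\ge 2$.

A \emph{projection field} is a Borel map $P$ from $\R^d$ to the orthogonal projections of $\R^d$. Let $\N_\mu(P)\in[0,\infty]$ be the least constant such that
\begin{equation}\label{defN}
\Big|\iint g(x)\cdot P(x)k(x-y)f(y)\,d\mu(y)\,d\mu(x)\Big|\le \N_\mu(P)\|f\|_{L_2(\mu)}\|g\|_{L_2(\mu)}
\end{equation}
for all bounded Borel $f:\R^d\to\R$ and $g:\R^d\to\R^d$ with disjoint compact supports. It is finite whenever some bounded operator has the kernel $P(x)k(x-y)$ off the diagonal. On $\mu$ we only assume that, for some $\theta>0$,
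\begin{equation}\label{density}
\limsup_{r\to0}r^{-n}\mu(B(x,r))\le\theta\quad\text{for $\mu$-a.e. }x.
\end{equation}
This holds with a dimensional constant $\theta$ whenever $\mu=\Hn|_E$ is locally finite \cite[Theorem 6.2]{Ma}. Our first main result is the following.

\begin{thm}\label{main}
Let $\mu$ satisfy \eqref{density}, and let $P$ be a projection field.\\
$(1)$ Necessity: If $\operatorname{rank}P(x)\ge1$ for all $x$, then
\begin{equation}\label{growth}
[\mu]\lesssim_n\theta+\N_\mu(P).
\end{equation}
If $\operatorname{rank}P(x)\ge n$ for all $x$, then
\begin{equation}\label{mainineq}
\|R\|_\mu\lesssim_n\theta+\N_\mu(P).
\end{equation}
$(2)$ Characterization: Suppose that $\operatorname{rank}P(x)\ge n$ for all $x$. If $\mu$ is Ahlfors regular, then $\N_\mu(P)<\infty$ if and only if $\mu$ is uniformly rectifiable. If $\mu=\Hn|_E$ is finite and $\N_\mu(P)<\infty$, then $E$ is $n$-rectifiable.\\
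$(3)$ Sharpness: For $n\ge2$ there are a constant projection $P$ of rank $n-1$ and a purely unrectifiable Ahlfors regular measure $\mu$ with $\N_\mu(P)<\infty$.
\end{thm}

Next let $\Omega\subset\R^{d}$ be a bounded open set. We call it an Ahlfors regular domain if $\sigma=\Hn|_{\partial\Omega}$ is Ahlfors regular with support $\partial\Omega$, and the measure-theoretic outer unit normal $\nu$ exists $\sigma$-almost everywhere. Up to constant factors, the tangential gradient $\nabla_{\tan}S$ of the single layer potential and the double layer potential $K$ have the kernels
\[
\big(I-\nu(x)\otimes\nu(x)\big)k(x-y)\qquad\text{and}\qquad \nu(y)\cdot k(y-x).
\]
Their boundedness on $L_2(\sigma)$ is understood as in \eqref{defN}. When $[\sigma]<\infty$, this is equivalent to uniform boundedness of the truncations (Lemma \ref{trunc}).

\begin{thm}\label{layer}
$(1)$ For every Ahlfors regular domain in $\R^{n+1}$, $\nabla_{\tan}S$ is bounded on $L_2(\sigma)$ if and only if $\sigma$ is uniformly rectifiable.\\
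$(2)$ For every Ahlfors regular domain in $\R^2$, $K$ is bounded on $L_2(\sigma)$ if and only if $\sigma$ is uniformly rectifiable. On an arbitrary rectifiable Jordan curve, $K$ is bounded if and only if $[\sigma]<\infty$.\\
$(3)$ For every $n\ge2$ there is a connected Ahlfors regular domain in $\R^{n+1}$ such that $K$ is bounded on $L_2(\sigma)$ and $\sigma$ is not uniformly rectifiable.
\end{thm}

Both theorems depend on the next inequality, which has no error term.

\begin{thm}\label{jensen}
Let $\rho\ge0$ be a bounded measurable function on $\R^{d}$ with compact support, and let $V=k*\rho$. Suppose that $\Phi\in C^2(\R^d)$ satisfies
\begin{equation}\label{sub}
\operatorname{tr}\big(D^2\Phi(\xi)H^2\big)\ge0
\end{equation}
for all $\xi\in\R^d$ and all real symmetric matrices $H$ of trace zero. Then
\[
\int\Phi(V)\rho\,dx\ge\Phi(0)\int\rho\,dx.
\]
In particular, every orthogonal projection $P_0$ of rank at least $n$ satisfies
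\begin{equation}\label{sector}
\int|V|^2\rho\,dx\le d\int|P_0V|^2\rho\,dx.
\end{equation}
\end{thm}

A few comparisons are in order. Theorem \ref{main} weakens the hypothesis of Theorem \ref{known1} by one component, and part (3) shows that this is optimal. It extends Theorem \ref{known2} to all dimensions and to measurable directions. Since \eqref{mainineq} needs no lower density bound, the description in \cite{DT} carries over to $\N_\mu(P)$ for measures satisfying \eqref{density}. Condition \eqref{density} cannot be dropped: $\N_\mu(P)=0$ if $\mu$ is any measure on a line and $P$ annihilates that line. Theorem \ref{known1} is used only to pass from \eqref{mainineq} to rectifiability, and we do not reprove it.

Two steps of our proof have counterparts in lower bounds for commutators $[T,M_b]$. For real $b$ these follow from the median method \cite{LOR}, which Wei and Zhang \cite{WZ} extended to complex $b$; see also \cite{LL}. They cut a cube into four sets according to the quadrant containing the value of $b$. Their equipartition theorem places a fixed share of the values of $b$ on a second cube in each quadrant. Pairing opposite quadrants then leaves no room for cancellation.

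Here the analogue of the symbol is the field $P$. We cut the space into finitely many sets, on each of which $\ker P(x)$ stays in a narrow double cone. On each set we apply \eqref{sector}. For \emph{every} double cone $\{\xi:|P_0\xi|^2\le|\xi|^2/(2d)\}$, that inequality says that $V$ lies outside the cone on a set carrying at least $1/(2d)$ of the measure $|V|^2\rho\,dx$. For \eqref{growth} we cut by directions once more and, in the spirit of the median method, test with a function that equals one where its own potential is below its median.

Several other ideas are borrowed. Combining an extremal measure with the maximum principle is due to Eiderman, Nazarov and Volberg \cite{ENV}, and it is also used in \cite{NToV1}. Those papers apply it to convex integrands. The point of Theorem \ref{jensen} is that it applies to indefinite ones and gives an exact inequality. The algebra behind \eqref{sector} is that of Stein and Weiss \cite{SW} for conjugate harmonic functions. Absorbing a small perturbation of the kernel appears, for constant coefficients in the plane, in \cite{CMT}. The last step of \cite{NToV1} involves only $n$ components, but they are dictated by the measure, and the earlier steps need the remaining one.

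Section \ref{pre} collects notation and quoted results, and Section \ref{key} contains two reductions. Section \ref{median} proves Theorem \ref{jensen} and the median lemma. Theorem \ref{main} is proved in Sections \ref{nec} and \ref{sharp}, and Theorem \ref{layer} in Section \ref{lay}.

From now on, the constants $c,C$ and those implicit in $\lesssim$ and $\approx$ depend only on $n$, unless a subscript shows another parameter. The standard basis of $\R^d$ is $e_1,\dots,e_d$, and a superscript $j$ denotes the $j$-th component.

\section{Preliminaries}\label{pre}

\subsection{Regularized kernels}
Fix a smooth radial probability density $\phi$ supported in the unit ball. For $h>0$ put $\phi_h=h^{-d}\phi(\cdot/h)$ and $k_h=\phi_h*k$. Away from the origin, $k$ is the gradient of a harmonic function. Hence $k_h(z)=k(z)$ for $|z|\ge h$. Moreover $k_h^j$ is odd in $z_j$, $k_h(-z)=-k_h(z)$, and
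\begin{equation}\label{kh}
|k_h(z)|\lesssim(h+|z|)^{-n},\qquad|\nabla k_h(z)|\lesssim(h+|z|)^{-n-1}.
\end{equation}
Define
\[
\widetilde R_hf(x)=\int k_h(x-y)f(y)\,d\mu(y),\qquad
\Theta_h(\mu)=\sup_{x\in\R^d}\int\frac{h\,d\mu(y)}{(h+|x-y|)^{n+1}}.
\]
A decomposition into dyadic annuli gives
\begin{equation}\label{Theta}
h^{-n}\mu(B(x,2h))\lesssim\Theta_h(\mu)\lesssim[\mu].
\end{equation}
The quantities $[\mu]$, $\Theta_h(\mu)$, $\N_\mu(P)$ and $\|R\|_\mu$ do not increase when $\mu$ is restricted to a Borel set. All four are homogeneous of degree one in $\mu$.

\subsection{Non-homogeneous singular integrals}
The first result we quote is the $T(1)$ theorem without doubling, for the antisymmetric kernel $k$; see \cite{NTrV} and \cite[Chapter 9]{To}.

\begin{lem}\label{T1}
Suppose that $[\mu]\le A$ and that $\|R_\varepsilon\one_Q\|_{L_2(\mu|_Q)}\le A\mu(Q)^{1/2}$ for all cubes $Q$ and all $\varepsilon>0$. Then $\|R\|_\mu\lesssim A$.
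\end{lem}

The second can be found in \cite[Chapter 2]{To} and \cite{NToV2}.

\begin{lem}\label{sum}
If $[\mu_s]+\|R\|_{\mu_s}\le A$ for $1\le s\le M$, then $\|R\|_{\mu_1+\dots+\mu_M}\lesssim_MA$.
\end{lem}

In both lemmas the linear dependence on $A$ follows by multiplying the measures by $1/A$.

\subsection{Flatness coefficients}
For a closed set $E$ and $x\in E$, let
\[
\beta_E(x,r)=\inf_L\sup_{y\in E\cap B(x,r)}\frac{\operatorname{dist}(y,L)}{r},
\]
where $L$ runs over the affine hyperplanes. We recall the weak geometric lemma \cite{DS1,DS2}.

\begin{lem}\label{WGL}
Let $\mu$ be uniformly rectifiable with support $E$, and let $\eta>0$. Then every ball $B$ of radius $r$ centered on $E$ satisfies
\[
\int_B\int_0^r\one_{\{\beta_E(x,t)\ge\eta\}}\frac{dt}{t}\,d\mu(x)\lesssim_{\mu,\eta}r^n.
\]
\end{lem}

\section{Some key lemmas}\label{key}

The first lemma makes \eqref{density} uniform at small scales.

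\begin{lem}\label{exhaust}
If $\mu$ satisfies \eqref{density}, there are compact sets $F_1\subset F_2\subset\cdots$ whose union has full measure and such that $\limsup_{h\to0}\Theta_h(\mu|_{F_m})\lesssim\theta$ for every $m$.
\end{lem}

\begin{proof}
Let $F_m$ consist of the points $x$ with $|x|\le m$ and $\mu(B(x,r))\le2\theta r^n$ for all $r\le1/m$. It is closed because $x\mapsto\mu(B(x,r))$ is lower semicontinuous. By \eqref{density}, the union has full measure.

A ball of radius $r\le1/(2m)$ that meets $F_m$ lies in a ball of radius $2r$ centered on $F_m$, so its measure is at most $2^{n+1}\theta r^n$. Summing over dyadic annuli, we obtain for $h\le1/(2m)$
\[
\Theta_h(\mu|_{F_m})\lesssim\theta+hm^{n+1}\mu(F_m).\qedhere
\]
\end{proof}

The second lemma removes the restriction to disjoint supports. The argument follows Liaw and Treil \cite{LT}.

\begin{lem}\label{trunc}
For every projection field $P$ and every $h>0$, the operator norms on $L_2(\mu)$ satisfy
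\[
\|P\widetilde R_h\|\lesssim\N_\mu(P)+\Theta_h(\mu),\qquad\|\widetilde R_h-R_h\|\lesssim\Theta_h(\mu).
\]
\end{lem}

\begin{proof}
Take $\chi\in C_c^\infty(B(0,2))$ equal to $1$ on $B(0,1)$. Let $\mathcal B(f,g)$ be the form in \eqref{defN} with its kernel multiplied by $1-\chi((x-y)/h)$. By Fourier inversion, $\chi((x-y)/h)$ is an integral of the products $e^{i\zeta\cdot x/h}e^{-i\zeta\cdot y/h}$ against a fixed integrable function of $\zeta$. Therefore
\begin{equation}\label{Bh}
|\mathcal B(f,g)|\lesssim\N_\mu(P)\|f\|_{L_2(\mu)}\|g\|_{L_2(\mu)}
\end{equation}
for bounded $f,g$ with disjoint compact supports. The new kernel is bounded. So, by inner regularity, \eqref{Bh} also holds for bounded functions that vanish outside two disjoint bounded Borel sets.

Now let $f,g$ be any bounded functions with compact support. Partition $\R^d$ into cubes of diameter less than $h$. Select each cube independently with probability $1/2$, and let $U$ be the union of the selected cubes. The kernel of $\mathcal B$ vanishes when $x$ and $y$ lie in the same cube. Hence
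\[
\mathcal B(f,g)=4\,\mathbb E\,\mathcal B(f\one_U,g\one_{U^c}),
\]
and \eqref{Bh} holds for $f,g$.

Finally, any two of the kernels $k_h(z)$, $k(z)\one_{\{|z|>h\}}$ and $(1-\chi(z/h))k(z)$ differ by at most $Ch^{-n}\one_{\{|z|<2h\}}$. Schur's test and \eqref{Theta} give both estimates.
\end{proof}

\section{Median method for Riesz transforms}\label{median}

This section supplies the two tools of the method. In each proof, the test function is supported on a sublevel set of a potential that it generates.

\subsection{Proof of Theorem \ref{jensen}}
The kernel $k$ is locally integrable on $\R^d$. So for bounded $f$ with compact support, $k*f$ is bounded and continuous, and $(k*f)(x)=O(|x|^{-n})$ at infinity.

\begin{proof}[Proof of Theorem \ref{jensen}]
Subtracting a constant, we assume that $\Phi(0)=0$. Suppose that $\int\Phi(V)\rho\,dx<0$. Choose $\tau>0$ so small that the functional
\[
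J(f)=\int\big(\Phi(k*f)+\tau\big)f\,dx
\]
satisfies $J(\rho)<0$.

\emph{Step 1: a minimizer.} We minimize $J$ over the measurable functions with $0\le f\le\rho$. A minimizing sequence has a subsequence $(f_i)$ converging weak$^*$ in $L_\infty$ to some $f$ in the same class. Then $k*f_i\to k*f$ pointwise and boundedly. Hence $\Phi(k*f_i)\to\Phi(k*f)$ in $L_1(\operatorname{supp}\rho)$, and $J(f_i)\to J(f)$. Thus $f$ is a minimizer. Since $J(f)<0$, the support $F$ of the measure $f\,dx$ is a non-empty compact set.

\emph{Step 2: the first variation.} Define
\[
W(x)=\Phi\big((k*f)(x)\big)+\int k(y-x)\cdot\nabla\Phi\big((k*f)(y)\big)f(y)\,dy.
\]
This function is continuous on $\R^d$, and $W(x)=O(|x|^{-n})$ because $\Phi(0)=0$. If $0\le g\le f$ and $0\le t\le1$, then $f-tg$ is admissible. By Fubini's theorem,
\[
0\le\frac{d}{dt}\Big|_{t=0^+}J(f-tg)=-\int(W+\tau)g\,dx.
\]
So $W\le-\tau$ almost everywhere on $\{f>0\}$. By continuity,
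\begin{equation}\label{EL}
W\le-\tau\quad\text{on }F.
\end{equation}

\emph{Step 3: the maximum principle.} Off $F$, the field $k*f$ is the gradient of a harmonic function. Its components are harmonic, and its derivative $H$ is symmetric with trace zero. The second term of $W$ is harmonic off $F$. Thus \eqref{sub} gives
\[
\Delta W=\operatorname{tr}\big(D^2\Phi(k*f)H^2\big)\ge0\quad\text{on }\R^d\setminus F.
\]
Since $W$ tends to zero at infinity, \eqref{EL} implies $W\le0$ on $\R^d$. If $W$ vanished at some point, it would vanish on the closure of a component of $\R^d\setminus F$. That closure meets $F$, contrary to \eqref{EL}. Hence $W<0$ everywhere.

Choose $r_0$ with $F\subset B(0,r_0)$. For $r>r_0$, let $w(r)$ be the mean of $W$ over the sphere $|x|=r$. Then $w<0$ and $w(r)=O(r^{-n})$, so $w'(r_1)>0$ for some $r_1>r_0$. Since $W$ is subharmonic, $r^nw'(r)$ is non-decreasing. For $r\ge r_1$ it follows that
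\[
-w(r)\ge w(2r)-w(r)\ge r_1^nw'(r_1)\int_r^{2r}t^{-n}\,dt\ge2^{-n}r_1^nw'(r_1)\,r^{1-n}.
\]
This contradicts $w(r)=O(r^{-n})$ and proves the first assertion.

\emph{Step 4: proof of \eqref{sector}.} The case $P_0=I$ is trivial. Otherwise we rotate so that $\ker P_0=\R e_d$, and take
\[
\Phi(\xi)=d|P_0\xi|^2-|\xi|^2=n(\xi_1^2+\dots+\xi_n^2)-\xi_d^2.
\]
If $H$ is symmetric with trace zero, then
\[
\frac12\operatorname{tr}(D^2\Phi\,H^2)=n\sum_{i=1}^n\sum_{j=1}^dH_{ij}^2-\sum_{j=1}^dH_{dj}^2
\ge n\sum_{i=1}^nH_{ii}^2-\Big(\sum_{i=1}^nH_{ii}\Big)^2+(n-1)\sum_{i=1}^nH_{id}^2.
\]
The right side is non-negative by the Cauchy--Schwarz inequality. So $\Phi$ satisfies \eqref{sub}, and \eqref{sector} follows.
\end{proof}

\begin{rem}
For $n=1$, applying \eqref{sector} to $P_0$ and to $I-P_0$ shows that equality holds. This is the planar identity behind Theorem \ref{known2}. We do not know the best constant in \eqref{sector} for $n\ge2$.
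\end{rem}

We transfer \eqref{sector} to singular measures.

\begin{prop}\label{singular}
Let $\mu$ be finite with compact support, and let $P_0$ be an orthogonal projection of rank at least $n$. Then for every $h>0$,
\[
\|\widetilde R_h1\|_{L_2(\mu)}\le\sqrt d\,\|P_0\widetilde R_h1\|_{L_2(\mu)}+C\,\Theta_h(\mu)\,\mu(\R^d)^{1/2}.
\]
\end{prop}

\begin{proof}
Let $\rho=\phi_h*\mu$, so that $V=k*\rho=\widetilde R_h1$ on $\R^d$. By \eqref{kh}, we have $|V(x+z)-V(x)|\lesssim\Theta_h(\mu)$ for $|z|\le h$. For $A\in\{I,P_0\}$,
\[
\int|AV|^2\rho\,dx=\iint|AV(x+z)|^2\phi_h(z)\,dz\,d\mu(x).
\]
By Minkowski's inequality, $\|AV\|_{L_2(\rho\,dx)}$ and $\|AV\|_{L_2(\mu)}$ differ by at most $C\Theta_h(\mu)\mu(\R^d)^{1/2}$. Now apply \eqref{sector}.
\end{proof}

\subsection{A median lemma}
Let $\mu$ be a non-zero finite measure on a compact set $F$. For a continuous real function $g$ on $F$, put
\[
\med(g)=\inf\big\{t\in\R:\mu(\{g\le t\})\ge\tfrac12\mu(F)\big\}.
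\]
Each of the sets $\{g\le\med(g)\}$ and $\{g\ge\med(g)\}$ has measure at least $\mu(F)/2$. Also $|\med(g_1)-\med(g_2)|\le\sup_F|g_1-g_2|$.

\begin{lem}\label{medlem}
Let $a$ be a Borel field of unit vectors on $F$, let $h>0$, and set
\[
Df(x)=\int_F a(y)\cdot k_h(y-x)f(y)\,d\mu(y),\qquad x\in\R^d.
\]
There is a continuous function $f:F\to[0,1]$ such that
\[
\mu(\{f=1\})\ge\tfrac12\mu(F),\qquad\sup_{\R^d}Df\le\max\{\med(Df),0\}+C\Theta_h(\mu).
\]
\end{lem}

\begin{proof}
Write $\Theta=\Theta_h(\mu)$, which is positive and finite. Let $\Psi:\R\to[0,1]$ be Lipschitz, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. The map
\[
f\longmapsto\Psi\Big(\frac{Df-\med(Df)}{\Theta}\Big)
\]
sends the closed convex set $C(F;[0,1])$ continuously into itself. By \eqref{kh}, $|\nabla Df|\lesssim\Theta/h$ for all such $f$, so the range is equicontinuous. Schauder's theorem provides a fixed point $f$.

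We have $f=1$ wherever $Df\le\med(Df)$ on $F$, which gives the first property. On $\{f>0\}$ we have $Df\le\med(Df)+\Theta$. By the gradient bound, $Df\le\med(Df)+C\Theta$ on the closed $h$-neighborhood of this set. Outside that neighborhood $Df$ is harmonic, and it tends to zero at infinity. The maximum principle gives the second property.
\end{proof}

\section{Proof of the necessity of Theorem \ref{main}}\label{nec}

Put $\Lambda=\theta+\N_\mu(P)$, which we may assume finite.

\subsection{The growth estimate}

\begin{proof}[Proof of \eqref{growth}]
Let $a(y)$ be the first non-zero vector among $P(y)e_1,\dots,P(y)e_d$, normalized to have length one. Then $a$ is a Borel field with $Pa=a$. Fix a ball $B=B(x_0,r)$ and a set $F_m$ from Lemma \ref{exhaust} with $\mu(B\cap F_m)>0$.

Consider the $2d$ points $p=x_0\pm2re_j$. For $y\in B$ we have $r\le|y-p|\le3r$. If $|a(y)\cdot e_j|\ge d^{-1/2}$, the two numbers $a(y)\cdot(y-x_0\mp2re_j)$ differ by at least $4rd^{-1/2}$. So for every $y\in B$, one of the points $p$ satisfies $|a(y)\cdot k(y-p)|\ge cr^{-n}$.

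By the pigeonhole principle and inner regularity, a single $p$ works on a compact set $F\subset B\cap F_m$ with $\mu(F)\ge\mu(B\cap F_m)/(3d)$. Changing the sign of $a(y)$ where necessary, we get
\begin{equation}\label{cone}
a(y)\cdot k(y-p)\ge cr^{-n},\qquad y\in F.
\end{equation}

Choose $h<r$ so small that $\Theta_h(\mu|_F)\lesssim\theta$, and apply Lemma \ref{medlem} to $\mu|_F$. On $L_2(\mu|_F)$, the operator $D$ is the adjoint of $g\mapsto a\cdot P\widetilde R_hg$. By Lemma \ref{trunc}, its norm is at most $C\Lambda$. Since $Df\ge\med(Df)$ on at least half of $F$,
\[
\tfrac12\mu(F)\max\{\med(Df),0\}^2\le\|Df\|_{L_2(\mu|_F)}^2\lesssim\Lambda^2\mu(F).
\]
Therefore $\sup_{\R^d}Df\lesssim\Lambda$. On the other hand, $k_h(y-p)=k(y-p)$ on $F$, so \eqref{cone} gives $Df(p)\ge\frac c2r^{-n}\mu(F)$. Hence $\mu(B\cap F_m)\lesssim\Lambda r^n$. Let $m\to\infty$.
\end{proof}

\subsection{The missing component}

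\begin{proof}[Proof of \eqref{mainineq}]
By \eqref{growth} and \eqref{Theta}, we now know that $\Theta_h(\mu)\lesssim\Lambda$ for every $h>0$.

The orthogonal projections of rank at least $n$ form a compact set. So there are $M\lesssim1$ such projections $P_1,\dots,P_M$ and a Borel partition $\R^d=E_1\cup\dots\cup E_M$ with
\begin{equation}\label{close}
\|P(x)-P_s\|\le\frac1{2\sqrt d},\qquad x\in E_s.
\end{equation}
Fix $s$, a cube $Q$ and $h>0$. Put $G=Q\cap E_s$ and $V=\widetilde R_h\one_G$, which is a bounded function. Apply Proposition \ref{singular} to $\mu|_G$, and then use \eqref{close}:
\begin{align*}
\|V\|_{L_2(\mu|_G)}&\le\sqrt d\,\|P_sV\|_{L_2(\mu|_G)}+C\Lambda\mu(G)^{1/2}\\
&\le\sqrt d\,\|PV\|_{L_2(\mu|_G)}+\tfrac12\|V\|_{L_2(\mu|_G)}+C\Lambda\mu(G)^{1/2}.
\end{align*}
Lemma \ref{trunc} gives $\|PV\|_{L_2(\mu)}\lesssim\Lambda\mu(G)^{1/2}$. We absorb the middle term and use the second estimate of Lemma \ref{trunc} to obtain
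\[
\|R_h\one_G\|_{L_2(\mu|_G)}\lesssim\Lambda\mu(G)^{1/2}.
\]
This is the testing condition of Lemma \ref{T1} for the measure $\mu|_{E_s}$. Hence $\|R\|_{\mu|_{E_s}}\lesssim\Lambda$ for every $s$, and Lemma \ref{sum} yields $\|R\|_\mu\lesssim\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (2)]
Taking $\varepsilon$ smaller than the distance between the supports in \eqref{defN}, we see that $\N_\mu(P)\le\|R\|_\mu$. Together with \eqref{mainineq}, this shows that the two quantities are finite simultaneously. Now apply Theorem \ref{known1}.
\end{proof}

\section{Proof of the sharpness of Theorem \ref{main}}\label{sharp}

In this section $n\ge2$. We use a simple product example, which may be known to experts and is the model for Section \ref{lay}.

Let $\mathcal C\subset[0,1]^2$ be the four-corner Cantor set. Its $N$-th generation consists of $4^N$ squares of side $4^{-N}$. Let $\gamma$ be the probability measure on $\mathcal C$ that gives mass $4^{-N}$ to each of these squares. Let $\mu_0$ be the product of $\gamma$ with Lebesgue measure on $\R^{n-1}$. Then $[\mu_0]\lesssim1$, and the restriction of $\mu_0$ to $E_0=\mathcal C\times[0,1]^{n-1}$ is Ahlfors regular.

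\begin{lem}\label{cylinder}
For $3\le j\le d$ and $h\in2^{\mathbb Z}$, the norm of $\widetilde R_h^j$ on $L_2(\mu_0)$ is at most $C$.
\end{lem}

\begin{proof}
For $i\in\mathbb Z$, let $T_i$ be the operator on $L_2(\mu_0)$ with kernel $t_i(x-y)$, where $t_i=k^j_{2^{i-1}}-k^j_{2^i}$. Then $T_i^*=-T_i$. The function $t_i$ is supported in $\{|z|\le2^i\}$, with $|t_i|\lesssim2^{-in}$ and $|\nabla t_i|\lesssim2^{-i(n+1)}$. It is odd in $z_j$, so integrating first in that variable gives $\int t_i(z-y)\,d\mu_0(z)=0$ for every $y$.

For $l\le i$, the kernel of $T_iT_l$ therefore satisfies
\[
\Big|\int\big(t_i(x-z)-t_i(x-y)\big)t_l(z-y)\,d\mu_0(z)\Big|\lesssim2^{l-i}2^{-in}\one_{\{|x-y|\le2^{i+1}\}}.
\]
By Schur's test and taking adjoints, $\|T_iT_l\|\lesssim2^{-|i-l|}$ for all $i,l$. The Cotlar--Stein lemma bounds all finite sums of distinct $T_i$ uniformly. So $\widetilde R^j_h-\widetilde R^j_{h'}$ is uniformly bounded for dyadic $h<h'$. Let $h'\to\infty$, and note that $k_{h'}\to0$ uniformly.
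\end{proof}

\begin{proof}[Proof of Theorem \ref{main} (3)]
Let $\mu=\mu_0|_{E_0}$, and let $P$ be the projection onto the span of $e_3,\dots,e_d$. Lemma \ref{cylinder} gives $\N_\mu(P)<\infty$.

The corners of every square of the construction belong to $\mathcal C$. So for $x\in E_0$ and $0<r\le1$, the set $E_0\cap B(x,r)$ contains all vertices of a $d$-dimensional cube of side at least $cr$. Hence there is $c_0=c_0(n)>0$ with
\begin{equation}\label{nonflat}
\beta_{E_0}(x,r)\ge c_0,\qquad x\in E_0,\ 0<r\le1.
\end{equation}
If an Ahlfors regular set has an approximate tangent plane at $x$, its flatness coefficients at $x$ tend to zero with $r$. Thus $E_0$ has no such point, and it is purely unrectifiable \cite[Chapter 15]{Ma}.
\end{proof}

\section{Layer potentials}\label{lay}

This section contains the proof of Theorem \ref{layer}.

\subsection{The positive results}

\begin{proof}[Proof of Theorem \ref{layer} (1) and (2)]
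Extend $\nu$ to a Borel unit field on $\R^d$. Boundedness of $\nabla_{\tan}S$ means that $\N_\sigma(I-\nu\otimes\nu)<\infty$, and this field has rank $n$. By duality, boundedness of $K$ means that $\N_\sigma(\nu\otimes\nu)<\infty$, and this field has rank $n$ when $n=1$. So the statements about Ahlfors regular domains follow from Theorem \ref{main} (2).

On a rectifiable Jordan curve, boundedness of $K$ gives $[\sigma]<\infty$ by \eqref{growth}. Conversely, if $[\sigma]<\infty$ then $\|R\|_\sigma<\infty$ by David's theorem \cite{Da}, so $K$ is bounded.
\end{proof}

\subsection{The counterexample}
Let $n\ge2$. We replace $E_0$ by thin boxes, so that the normal rarely points in the first two directions.

Fix $N\ge1$ and put $h=4^{-N}$. Let $\mathcal Q_N$ be the family of products of a square of the $N$-th generation of $\mathcal C$ with a cube of the grid of side $h$ in $[0,1]^{n-1}$. Each $Q\in\mathcal Q_N$ is a cube of side $h$ with $\mu_0(Q)=h^n$. The centers $c_Q$ are $h$-separated in the maximum norm. A ball of radius $r\ge h$ contains at most $C(r/h)^n$ of them. Consequently, for every $Q$,
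\begin{equation}\label{count}
\sum_{Q'}\frac{h^{n+1}}{(h+|c_Q-c_{Q'}|)^{n+1}}\lesssim1,\qquad
\sum_{Q'}\frac{h^{n}}{(h+|c_Q-c_{Q'}|)^{n}}\lesssim N.
\end{equation}

Consider the matrices $A^j_{QQ'}=h^nk_h^j(c_Q-c_{Q'})$ on $\ell_2(\mathcal Q_N)$. Their diagonal entries vanish, and $k_h$ may be replaced by $k$ in the other entries. We claim that
\begin{equation}\label{matrix}
\|A^j\|\lesssim N\quad(j=1,2),\qquad\|A^j\|\lesssim1\quad(3\le j\le d).
\end{equation}
The first bound follows from \eqref{count} and Schur's test. For the second, compare $A^j$ with the matrix of $\widetilde R_h^j$ in the orthonormal system $(h^{-n/2}\one_Q)$ of $L_2(\mu_0)$. By \eqref{kh}, their entries differ by at most $Ch^{n+1}(h+|c_Q-c_{Q'}|)^{-n-1}$. So the bound follows from \eqref{count} and Lemma \ref{cylinder}.

Define
\[
D_Q=c_Q+\Big[-\frac h4,\frac h4\Big]^n\times\Big[-\frac h{4N^2},\frac h{4N^2}\Big],\qquad
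\Sigma_N=\bigcup_{Q\in\mathcal Q_N}\partial D_Q,\qquad\sigma_N=\Hn|_{\Sigma_N}.
\]
The boxes are at mutual distance at least $h/2$. Each $\partial D_Q$ has area comparable to $h^n$ and is Ahlfors regular with constants depending only on $n$. Comparing with $\mu_0$ at scales larger than $h$, we see that $\sigma_N$ is Ahlfors regular uniformly in $N$. Let $\nu$ be a unit normal on $\Sigma_N$.

\begin{lem}\label{boxes}
We have $\N_{\sigma_N}(\nu\otimes\nu)\lesssim1$, uniformly in $N$.
\end{lem}

\begin{proof}
For real bounded $f,g$ with disjoint compact supports, we must estimate
\[
\iint g(x)\,\nu(x)\cdot k(x-y)f(y)\,d\sigma_N(y)\,d\sigma_N(x).
\]
Write $\|\cdot\|_Q$ for the norm of $L_2(\partial D_Q)$.

First let $x$ and $y$ lie on the same box. Its boundary consists of $2d$ pieces of hyperplanes. On each piece the Riesz transform is bounded by the classical theory. By Lemma \ref{sum}, the contribution of the box is at most $C\|f\|_Q\|g\|_Q$, and we can sum over $Q$.

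Next let $x\in\partial D_Q$ and $y\in\partial D_{Q'}$ with $Q\ne Q'$. Then
\[
|k(x-y)-k(c_Q-c_{Q'})|\lesssim h|c_Q-c_{Q'}|^{-n-1}.
\]
By \eqref{count}, replacing $k(x-y)$ with $k(c_Q-c_{Q'})$ costs at most $C\|f\|_{L_2(\sigma_N)}\|g\|_{L_2(\sigma_N)}$. What remains is
\[
\sum_{j=1}^d\sum_{Q,Q'}A^j_{QQ'}\,g_Q^j\,f_{Q'},\qquad
f_Q=h^{-n/2}\int_{\partial D_Q}f\,d\sigma_N,\quad g^j_Q=h^{-n/2}\int_{\partial D_Q}\nu^jg\,d\sigma_N.
\]
We have $|f_Q|\lesssim\|f\|_Q$ and $|g_Q^j|\lesssim\|g\|_Q$. Since $d\ge3$, the components $\nu^1$ and $\nu^2$ vanish on the two faces orthogonal to $e_d$. The other faces have total area at most $Ch^nN^{-2}$. So $|g^j_Q|\lesssim N^{-1}\|g\|_Q$ for $j=1,2$. Now \eqref{matrix} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{layer} (3)]
Apply the similarity $x\mapsto4^{-N}(x+e_1)$ to the boxes of the $N$-th family, and let $\Sigma_N'$ be the image of $\Sigma_N$. Let $\Omega$ be the ball $B(0,2d)$ with the origin and all these closed boxes removed. The boxes are pairwise disjoint and accumulate only at the origin. So $\Omega$ is open and connected, and
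\[
\partial\Omega=\partial B(0,2d)\cup\{0\}\cup\bigcup_{N\ge1}\Sigma_N'.
\]
The block $\Sigma_N'$ lies in the slab $4^{-N}\le x_1\le2\cdot4^{-N}$ and in $B(0,C4^{-N})$. Its area is comparable to $4^{-Nn}$. Summing a geometric series, we find that $\sigma$ is Ahlfors regular. The normal exists away from the origin and the edges of the boxes.

The constant in Lemma \ref{boxes} is invariant under similarities, so $K$ is uniformly bounded on each block. For $N<M$, the distance between $\Sigma_N'$ and $\Sigma_M'$ is at least $4^{-N}/2$. The parts of $K$ acting between these two blocks therefore have Hilbert--Schmidt norm at most
\[
C4^{Nn}\big(4^{-Nn}4^{-Mn}\big)^{1/2}=C2^{-n(M-N)}.
\]
The outer sphere is smooth and lies at positive distance from the rest of $\partial\Omega$. By Schur's test, $K$ is bounded on $L_2(\sigma)$.

It remains to exclude uniform rectifiability. The Hausdorff distance between $\Sigma_N$ and $E_0$ is at most $\sqrt d\,4^{-N}$. By \eqref{nonflat}, $\beta_{\Sigma_N}(x,r)\ge c_0/4$ for $x\in\Sigma_N$ and $C4^{-N}\le r\le1$. After rescaling, for large $N$,
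\[
\int_{\Sigma_N'}\int_0^{4^{-N}}\one_{\{\beta_{\partial\Omega}(x,t)\ge c_0/4\}}\frac{dt}t\,d\sigma(x)\gtrsim N4^{-Nn}.
\]
Since $\Sigma_N'$ has diameter at most $C4^{-N}$, the conclusion of Lemma \ref{WGL} fails for $\sigma$.
\end{proof}

We end with two remarks on the higher-dimensional case.

\begin{rem}
Lemma \ref{boxes} uses only that the first two components of $\nu$ vanish on the faces orthogonal to $e_d$. In $\mathbb C^m=\R^{2m}$ with $m\ge2$, the field $\mathrm i\nu$ has the same property. The real and imaginary parts of the Bochner--Martinelli kernel are multiples of $\nu(y)\cdot k(y-x)$ and $(\mathrm i\nu(y))\cdot k(y-x)$. So the Bochner--Martinelli operator is also bounded on the boundary of the above domain, and its boundedness does not imply uniform rectifiability.
\end{rem}

\begin{rem}
Suppose that $\Hn(\partial\Omega)<\infty$, and that every small ball centered on $\partial\Omega$ contains balls of comparable radius in $\Omega$ and in its exterior. Then $\nu$ exists almost everywhere, and the relative isoperimetric inequality gives lower Ahlfors regularity. If $K$ is bounded, \eqref{growth} gives upper regularity, and $\sigma$ is uniformly rectifiable by the theorem of David and Jerison \cite{DJ}. For such domains, boundedness of $K$ is thus equivalent to uniform rectifiability in every dimension. For general domains with $n\ge2$, we do not have a geometric description of the boundedness of $K$.
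\end{rem}

\end{document}
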